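\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbf C}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\kob}{\mathsf k}
\newcommand{\uU}{\underline U}

\title{Global $C^\infty$ Regularity of Biholomorphic Mappings for Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{0. Introduction}

Let $\Om_1,\Om_2\subset\CC^n$ be bounded pseudoconvex domains with $C^\infty$ boundaries, and let $F:\Om_1\to\Om_2$ be biholomorphic. Fefferman \cite{F} proved that $F$ extends to a diffeomorphism of the closures when the domains are strictly pseudoconvex. By the work of Bell and Ligocka \cite{BL} and Bell \cite{Be}, it is enough that the Bergman projection of one of the domains preserve smoothness up to the boundary. This covers domains of finite type \cite{Ca}, and domains with a defining function that is plurisubharmonic on the boundary \cite{BS1}. But Christ \cite{Ch}, building on Barrett \cite{B2}, showed that the worm domains lack this property. The extension problem has remained open in general; see \cite{Kr}, where the conclusion is asserted under the additional hypothesis that $F$ and $F^{-1}$ are H\"older continuous of order greater than $(n-1)/n$.

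\begin{theorem}
In every dimension $n$, each biholomorphic mapping between bounded pseudoconvex domains in $\CC^n$ with $C^\infty$ boundaries extends to a $C^\infty$ diffeomorphism of the closures.
\end{theorem}

The conclusion is false for piecewise smooth boundaries \cite{Fr}, and for smoothly bounded domains in general complex manifolds \cite{B1}.

Part of the proof resembles the scheme of \cite{Ch}. There the winding of the boundary, which destroys regularity, is isolated as one coefficient of a problem in two real variables. After conjugation by a weight, that problem satisfies an \emph{a priori} inequality for all exponents outside a discrete set, and the inequality is used to reach a contradiction. Here we study the conormal covector of $\p\Om_1$, carried into $\Om_2$ by $F$ along a transverse half-disc. Conjugation by the exponential of the accumulated winding turns its normal component into a function $B$ that is nearly holomorphic and is nonnegative on the diameter. An \emph{a priori} inequality shows that $B$ is nearly a quadratic polynomial at every scale, so that no order of vanishing strictly between $0$ and $2$ is possible.

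The main task is to show that $B$ does not vanish on the boundary. A zero could arise in two ways. The inward normals of the two domains might point in opposite directions, as for the map $\z\mapsto-1/\z$ of a half-plane. Or they might point in independent, commuting directions, as for the map that exchanges the factors of a bidisc. We exclude the first possibility by the maximum principle, and the second by comparing rates of winding in the two domains.

Reflection of tangent hyperplanes and of conormal covectors goes back to \cite{NWY} and \cite{L}. The winding is measured by the form of D'Angelo \cite{D}, which Boas and Straube \cite{BS2} showed to be closed on the null space of the Levi form. The large parameter in the last section is borrowed from Kohn \cite{K}. For real analytic boundaries, Edigarian \cite{E} has recently proved an extension theorem without pseudoconvexity. His argument rests on finiteness of type, which is not available here.

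\S\S1 and 2 contain the geometric preliminaries and the reduction to a half-disc. The boundary condition is established in \S3, and the \emph{a priori} inequality in \S4. The first kind of zero is excluded in \S5, and the second in \S\S6 and 7. This gives H\"older continuity, from which smoothness is deduced in \S8.

\section*{1. The Winding Form}

In this section $\Om$ is either domain. Let $r\in C^\infty(\overline\Om)$ be positive in $\Om$ and equal, near $\p\Om$, to the distance to $\p\Om$. We call $r(z)$ the \emph{depth} of $z$, and the nearest boundary point $\pi z$ its \emph{foot}. Unless otherwise stated we consider only points of depth at most a small constant $r_0$. The symbols $\lesssim$ and $\approx$ indicate uniform constants, and $A\lessapprox A'$ means that $A\le C_\e r^{-\e}A'$ for every $\e>0$. The letter $\sigma$ denotes a small positive exponent, which may decrease from one occurrence to the next.

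Real tangent vectors are regarded as elements of $\CC^n$, and $J$ is multiplication by $i$. Put
\[
N=\operatorname{grad}r,\qquad T=-iN,\qquad \vt=dr\circ J,\qquad \nu=2i\p r=\vt+i\,dr .
\]
Then $\nu$ is complex linear, $\nu(T)=1$, and $N,T,\nu$ are constant along each normal. Let $\vt_0$ be the restriction of $\vt$ to $\p\Om$, and define on $\p\Om$
\[
\al=d\vt_0(\,\cdot\,,T),\qquad \Lambda=d\vt_0-\al\wedge\vt_0 .
\]
Extend $\vt_0,\al,\Lambda$ by pulling back under $\pi$. The real form $\al$ is the winding form. Set
\[
\mu=\nu-2ir\al^{1,0}=(dr-r\al)\circ J+i(dr-r\al).
\]

For $X\in\CC^n$ let $X'$ be its orthogonal projection onto $\ker\nu$, and let $\ell(X)^2$ be the value of $\Lambda(X',JX')$ at the foot. This is the Levi form. It is smooth and nonnegative, so $\ell$ is a seminorm and is a locally Lipschitz function of the point and the vector. Define
\[
\|X\|=|X|+r^{-1}|\nu(X)|+r^{-1/2}\ell(X),
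\]
and use the same notation for the dual norms of forms. On the boundary $\Lambda$ annihilates $T$, while $\pi_*X=X'+O(r|X|)$ modulo $T$. Hence the relations $\Lambda(X,JX)=\ell(X)^2$ and $|\Lambda(X,Y)|\le\ell(X)\ell(Y)$ persist in $\Om$, with errors that are both $O(r|X||Y|)$ and $O(r^{3/2}\|X\|\|Y\|)$.

\begin{lemma}
For some smooth function $c$,
\begin{gather}
d\nu=d\vt=\al^{0,1}\wedge\nu+\al^{1,0}\wedge\bar\nu+\Lambda+c\,dr\wedge\vt+O(r), \tag{1.1}\\
\|d\al\|\lesssim r^{1/2},\qquad \|d\mu-\al\wedge\mu-\Lambda\|\lesssim r^{3/2}. \tag{1.2}
\end{gather}
\end{lemma}

\begin{proof}
Writing $z=\pi z+rN$ gives $\vt=\vt_0+r\psi$, where $\psi=\langle T,dN\rangle$. Since the Hessian of $r$ is symmetric and annihilates $N$, we have $\psi=\al\circ J$ on complex tangent vectors to $\p\Om$. Thus $\psi_0=\psi-\al\circ J$ has the form $c_1dr+c\,\vt+r\psi_1$, with smooth $c_1,c,\psi_1$. Substitution into
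\[
d\vt=\al\wedge\vt_0+\Lambda+dr\wedge\psi+r\,d\psi
\]
gives (1.1). It follows that $\|d\vt\|+\|\psi_0\|+\|d\psi_0\|\lesssim r$.

On $\p\Om$ the Lie derivative $\mathcal L_T\vt_0$ equals $-\al$, so $d\al=-\mathcal L_T\Lambda-\mathcal L_T\al\wedge\vt_0$. For constant $X,Y\in\CC^n$, regard $X',Y'$ as vector fields on $\p\Om$. Then
\[
(\mathcal L_T\Lambda)(X',JY')=T[\Lambda(X',JY')]+O\big(|X|\ell(Y)+\ell(X)|Y|\big).
\]
The first term on the right is symmetric in $X,Y$, and on the diagonal equals $T[\ell(X)^2]=O(|X|\ell(X))$. Polarization gives $\|d\al\|\lesssim r^{1/2}$. Finally $\mu=\vt_0+r\psi_0+i(dr-r\al)$, whence
\[
d\mu-\al\wedge\mu=\Lambda+d(r\psi_0)-r\al\wedge\psi_0-ir\,d\al . \qedhere
\]
\end{proof}

We record two consequences of (1.1). For a holomorphic curve $g$ and a constant vector $Y$,
\begin{gather}
-\Delta(r\circ g)=\ell(g')^2+O\big(|\nu(g')||g'|+r|g'|^2\big), \tag{1.3}\\
\p_{\bar\z}(\nu\circ g)(Y)=\al^{0,1}(g')\nu(Y)-\overline{\nu(g')}\,\al^{1,0}(Y)
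+O\big(r^{1/2}\min(\|g'\||Y|,\,|g'|\|Y\|)\big). \tag{1.4}
\end{gather}

Let $\kob$ be the infinitesimal Kobayashi metric. Then
\[
|X|\lesssim\kob(X)\lesssim r^{-1}|\nu(X)|+r^{-1/2}|X|,\qquad
\kob_{z+sN}(X)\lesssim\kob_z(X)\quad(0\le s\le r_0). \tag{1.5}
\]
The first two inequalities come from Cauchy's estimate and from linear discs. For the third, shrink a competing disc by a fixed factor and translate it by $sN(z)$.

By Diederich and Forn\ae ss \cite{DF}, there are $q>0$ and a function $\varrho$, equal to $r$ times a positive function in $C^\infty(\overline\Om)$, such that $-\varrho^q$ is plurisubharmonic in $\Om$.

We shall often use the following fact, referred to as \emph{interpolation}. Suppose that all derivatives of a function $\phi$ on a unit ball are $O(\de^{-C})$, with $C$ independent of the order, and that $\|\phi\|_{L^q}\le m$, where $m\ge\de^{C}$. Then on compact subsets, $\phi$ and each of its derivatives are $O(\de^{-\e}m)$ for every $\e>0$. Indeed, on a ball of radius $\de^\e$, $\phi$ is within $m$ of a Taylor polynomial of bounded degree, and all quasinorms on such polynomials are equivalent.

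\begin{lemma}
Let $g$ be a holomorphic map of the unit disc into $\Om$, and let $\de=r(g(0))$. On compact subsets of the disc, $\de\lessapprox r\circ g\lessapprox\de$. Moreover $\|X\|\lessapprox\kob(X)$.
\end{lemma}

\begin{proof}
Superharmonicity gives $\|r\circ g\|_{L^q}\lesssim\de$. Since $g$ is bounded, all derivatives of $r\circ g$ are locally bounded, so by interpolation they and $r\circ g$ are $\lessapprox\de$. Recentering the disc gives the lower bound. The first derivatives control $\nu(g')$, and then (1.3) controls $\ell(g')$.
\end{proof}

Interpolation along discs is also used in \cite[Lemma 4.1]{E}. Some loss in Lemma 2 is unavoidable \cite{FL}.

\section*{2. Reduction to a Half-Disc}

Let $G=F^{-1}$. We identify $\Om_1$ with $\Om_2$, and regard $z$ and $w=F(z)$ as two coordinate systems on one manifold. A subscript $j$ indicates an object of \S1 belonging to $\Om_j$; thus $|X|_1=|dz(X)|$ and $|X|_2=|dw(X)|$. \emph{Every definition and statement below has a counterpart with the indices exchanged.} Hopf's lemma applied to $\varrho_j^q$ gives the familiar bounds $r_1^C\lesssim r_2\lesssim r_1^{1/C}$ \cite{R}. So either depth may be used in expressions such as $r^\sigma$ and $r^{-\e}$.

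Call a function \emph{tame} if it is a polynomial in smooth functions of $(z,w)\in\overline\Om_1\times\overline\Om_2$, holomorphic functions of polynomial growth, and conjugates of the latter. Derivatives of tame functions are tame. To a tame function $\phi$ we may assign a \emph{weight} $(a_1,a_2)\in\mathbf Z^2$, and we then put
\[
\nabla\phi=d\phi-(a_1\al_1+a_2\al_2)\phi .
\]
The weights of $r_1,r_2$ are $(1,0),(0,1)$. Say that $\phi$ is \emph{moderate} if $|\phi|\lessapprox r_1^{a_1}r_2^{a_2}$, and \emph{negligible} if this holds with an extra factor $r^\sigma$. By Lemma 2 and interpolation along discs, $|\nabla_X\phi|\lessapprox r_1^{a_1}r_2^{a_2}\kob(X)$ for moderate $\phi$, with an extra factor $r^\sigma$ if $\phi$ is negligible.

Let $E_j$ be $\nabla$ in the direction of the $(1,0)$ part of $T_j$. We agree that $E_j$ and $\bar E_j$ lower the $j$-th weight by one. They then preserve both classes. If $\bar X$ denotes differentiation along the $(0,1)$ part of $X$, then (1.4), (1.5) and the identity $\nu_j(T_j)=1$ give
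\[
\kob\big(\bar XT_j+\al_j^{0,1}(X)T_j\big)\lessapprox r_j^{-1/2}\kob(X). \tag{2.1}
\]
Each commutator $[\bar E_i,E_j]$ is a combination of derivatives along such vectors and of multiples of $d\al_1,d\al_2$ evaluated on $\bar T_i,T_j$. By (1.2) and (2.1),
\[
[\bar E_i,E_j]\ \text{ takes moderate functions to negligible ones.} \tag{2.2}
\]

Define
\begin{gather*}
b_1=\mu_1(T_2)=2iE_2r_1,\qquad \be_1=b_1r_2/r_1,\qquad \om_1=r_1|N_1|_2,\\
\chi_1(z)=-\int_{r_1(z)}^{r_0}\al_2(N_1)(\pi_1z+sN_1)\,ds,\qquad U_1=e^{-\chi_1}r_2,\qquad I_1=r_1U_1 .
\end{gather*}
Thus $\chi_1$ is the winding in $\Om_2$ accumulated along a normal of $\Om_1$. We have $|\be_1|\lessapprox1$, and
\[
|r_1N_1\chi_1|\lesssim\om_1\lesssim1,\qquad r_1N_1\log U_1=\Re\be_2 . \tag{2.3}
\]

\begin{lemma}
The form $\mathsf e=d\chi_1-\al_2$ satisfies $|\mathsf e(X)|\lesssim\min(\kob(X),\,r_1^{\sigma-1}|X|_1)$. In the coordinates $z$, its first derivatives are $O(r_1^{\sigma-2})$.
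\end{lemma}

\begin{proof}
Let $X_s$ be the image of $X$ under the differential of $z\mapsto\pi_1z+sN_1$. Differentiation gives
\[
\mathsf e(X)=-\al_2(X_{r_0})-\int_{r_1}^{r_0}d\al_2(X_s,N_1)\,ds .
\]
Modulo $N_1$ we have $X_s=X+O(s|X|_1)$. By (1.2), (1.5) and Lemma 2, the integrand is $\lesssim s^{\sigma-1}\min(\kob(X),|X|_1/s)$. This proves the first assertion. The second follows by Cauchy's estimates for $F$ and interpolation on Euclidean balls of radius $r_1/2$.
\end{proof}

Call two points \emph{close} if they are joined by a path of Kobayashi length $O(r^\sigma)$. At close points the values of $\log r_j$, $\chi_j$ and $\be_j$ differ by $O(r^\sigma)$.

For $p\in\p\Om_1$ let $x\mapsto\gamma_p(x)$ be the integral curve of $T_1$ through $p$, and let $\eta_p(x)=\nu_1(\gamma_p(x))$. By Borel's lemma, extend both to functions of $\z=x+iy$ whose $\bar\p$ derivatives vanish to infinite order at $y=0$. Do this smoothly in $p$ and compatibly with translation in $x$. Then $(p,y)\mapsto\gamma_p(iy)=p+yN_1+O(y^2)$ parametrizes a collar, and $\gamma_p(iy)$ is close to $p+yN_1$.

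We work on a small fixed half-disc $D^+$ centered at $0$ in $\{y>0\}$. All constants are independent of $p$. Write $f=F\circ\gamma_p$, and write $\chi,U$ for the pullbacks of $\chi_1,U_1$. The failure of $\gamma_p,\eta_p$ to be holomorphic produces errors $O(y^\infty)$, which are absorbed by the other error terms. Let $\uU(\z)$ be the infimum of $U$ over the disc of radius $y/2$ about $\z$.

\begin{lemma}
On $D^+$ we have $\Delta U\le Cy^{\sigma-2}U$, and
\[
\uU(iy)/y\gtrsim\uU(iy')/y'\quad(y\le y'),\qquad y\lesssim\uU\lesssim1/y . \tag{2.4}
\]
There is a holomorphic function $H$ with $|H|\approx e^\chi$. The function $\chi$ is nontangentially bounded at almost every point of the diameter.
\end{lemma}

\begin{proof}
We have $dU\circ J=e^{-\chi}(\Re\mu_2-r_2\,\mathsf e\circ J)$. Taking the exterior derivative and using (1.2) and Lemmas 2 and 3 gives
\[
-\Delta U=e^{-\chi}\ell_2(f')^2+O(y^{\sigma-2}U).
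\]
So $U$ satisfies the weak Harnack inequality on discs of radius comparable to their height, and may be compared with subsolutions of $\Delta-Cy^{\sigma-2}$.

For the first inequality in (2.4), use the subsolution $t+t^{1+\sigma/2}$, where $t=1-|\z-iy'|/y'$, on a thin annulus $0<t<t_0$. The same argument at neighboring real points gives $U\gtrsim\rho\,\uU(i\rho)\,y/|\z|^2$ on the semicircle $|\z|=\rho$. For small fixed $R$, the function
\[
\Phi=y|\z|^{-2}\big(1+(y/R)^\sigma-4(|\z|/R)^\sigma\big)
\]
satisfies $\Delta\Phi\ge\sigma R^{-\sigma}y^{\sigma-1}|\z|^{-2}$. It is therefore a subsolution, and it is negative where $|\z|=R$. Comparison on $\rho<|\z|<R$ gives $\rho\,\uU(i\rho)\lesssim1$.

Since $f$ is harmonic up to negligible errors, Lemma 3 gives $|\Delta\chi|\lesssim|f'|^2+y^{\sigma-2}$. As $\Delta|f|^2=4|f'|^2$, the Green potential $\chi_0$ of $\Delta\chi$ is bounded. Choose $H$ with $\log|H|=\chi-\chi_0$. By Green's formula, $|d\chi|^2$ and $|d\chi_0|^2$ are integrable against $y\,dx\,dy$ near the diameter. So $\log H$ belongs locally to the Hardy space $H^2$, which proves the last assertion.
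\end{proof}

Let $\xi=\eta_p\circ G'(f)$. This is the conormal of $\Om_1$ written in the coordinates $w$, and it is holomorphic up to $O(y^\infty)$. Define
\[
B=e^\chi\,\xi(T_2),\qquad Q=H^2e^{-\chi}\,\xi\wedge\nu_2 .
\]
Then $|B|+|Q|\approx e^\chi|\xi|\gtrsim y^C$. By compatibility with translation, $B$ is the pullback of a single function $B_1$ on the collar.

\begin{lemma}
On $D^+$,
\begin{gather}
BU/y=\be_1+O(y^\sigma),\qquad |Q|\lessapprox r_2^{1/2}\,y/U, \tag{2.5}\\
|\bar\p B|\lesssim y^{\sigma-1}|B|+y^{-1}|Q|,\qquad
|\bar\p Q|\lessapprox y^{\sigma-1}|Q|+y^{-1}r_2^{1/2}|B|. \tag{2.6}
\end{gather}
In particular $|B|\lessapprox1$, $|Q|\lesssim y^\sigma$, and $|\bar\p B|\lesssim y^{\sigma}/U\lesssim y^{\sigma-1}$.
\end{lemma}

\begin{proof}
By Taylor's formula, $\eta_p-\nu_1\circ\gamma_p=2iy\,\p_{\bar\z}(\nu_1\circ\gamma_p)+O(y^2)$. So (1.4) gives $\|\eta_p-\mu_1\|_1\lesssim y^{3/2}$. Since $\|T_2\|_1\lessapprox1/r_2$, the first part of (2.5) follows. For the second, $|\xi(X)|\lessapprox y\,\kob(X)$, and $\kob(X)\lesssim r_2^{-1/2}|X|_2$ on $\ker\nu_2$.

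Along $f$, (1.4) and Lemma 2 give $\p_{\bar\z}\nu_2=\al_2^{0,1}(f')\nu_2$, with an error $\lessapprox r_2^{1/2}/y$. Hence $\nu_2(\p_{\bar\z}T_2)=-\al_2^{0,1}(f')$ with the same error, while $|\p_{\bar\z}T_2|\lesssim1/y$. By Lemma 3, $\p_{\bar\z}\chi=\al_2^{0,1}(f')+O(y^{\sigma-1})$. The terms containing $\al_2$ therefore cancel in $\bar\p B$ and in $\bar\p Q$, leaving (2.6).
\end{proof}

\section*{3. The Boundary Condition}

If $F$ were a diffeomorphism of the closures, $B$ would obviously be positive on the diameter. Without that information we argue by transporting measure between the two domains.

\begin{proposition}
$B$ is H\"older continuous up to the diameter of $D^+$, uniformly in $p$. Its value $B_1(p)$ at $\z=0$ satisfies $0\le B_1(p)\lesssim y/\uU(iy)$ for every small $y$.
\end{proposition}

\begin{proof}
Let $u=\det F'$ and $s=r_1/r_2$, and let $V_j$ be Lebesgue measure in $\Om_j$. For $\phi\ge0$ put
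\[
\langle\phi\rangle_j=\limsup_{t\to0}\frac1{\log(1/t)}\int_{t<r_1<r_0}\phi\,\frac{dV_j}{r_j}.
\]
We first show that for every $\e>0$,
\[
\langle|\be_1|^2\rangle_1+\langle|\be_1|^2\rangle_2<\infty,\qquad
\big\langle\mathbf 1_{\{\e\le s\le1/\e,\ |\be_1-1|\ge\e\}}\big\rangle_2=0. \tag{3.1}
\]
Derivatives are taken here in the coordinates $w$. Let $\kappa_t$ be a smooth function of $r_2/t$, equal to $0$ for $r_2\le t/2$ and to $1$ for $r_2\ge t$.

The function $\varphi=-\log\varrho_1$ satisfies $\Delta\varphi\ge q|d\varphi|^2$, and $|\be_1|\lesssim1+r_2|d\varphi|$. Since $\log|u|$ is harmonic, we also have $\Delta(e^\varphi|u|^{-2})\ge q|d\varphi|^2e^\varphi|u|^{-2}$. Integrate this inequality against $r_2^2\kappa_t\,dV_2$, and use $|\Delta(r_2^2\kappa_t)|\lesssim1$ and $e^\varphi|u|^{-2}dV_2\approx dV_1/r_1$. This bounds the first average in (3.1). Integrating $\Delta\varphi$ against $r_2\kappa_t\,dV_2$ bounds the second.

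Next, (1.3) gives $\Delta r_1\le C(r_1|G'|^2+|dr_1||G'|)$. Inserting this into
\[
\Delta\frac{r_1r_2}{r_1+r_2}=\frac{\Delta r_1+s^2\Delta r_2}{(1+s)^2}-\frac{2r_2|ds|^2}{(1+s)^3}
\]
and using $|dr_1|\lesssim s+r_2|ds|$, we find
\[
\frac{r_2|ds|^2}{(1+s)^3}\le-\Delta\frac{r_1r_2}{r_1+r_2}+C\big(1+|G'|+r_2|G'|^2\big).
\]
Because $G$ is bounded, $\int r_2|G'|^2dV_2<\infty$. So the integral of the right side against $\kappa_t\,dV_2$ is $O(\sqrt{\log(1/t)})$. Since $|\be_1-1|\lesssim r_2|ds|/s+r_2|G'|$, this completes the proof of (3.1).

Now we work on the half-discs. Let $\tilde u$ be a holomorphic function on $D^+$ with $|\tilde u|\approx|u|^2e^{-\chi}$, obtained by correcting $u^2/H$ by a bounded factor. By Lemma 5,
\[
|B|\lesssim1+|\be_1|,\qquad |\tilde uB|\lesssim(1+|\be_1|)\,s|u|^2,\qquad |\bar\p(\tilde uB)|\lesssim y^{\sigma}|u|^2/r_2 .
\]
Note that $s|u|^2dV_1/r_1=dV_2/r_2$. By (3.1), Fubini's theorem and Fatou's lemma, almost every $p$ has two properties. The means of $|B|^2+|\tilde uB|$ are bounded over some sequence of strips $y_i<y<2y_i$ with $y_i\to0$. And $y^{-\sigma/2}\bar\p(\tilde uB)$ is integrable over $D^+$.

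Fix such a $p$. The Cauchy transform of $\bar\p B$ is H\"older continuous. Subtracting it from $B$ leaves a holomorphic function of polynomial growth, whose boundary distribution is locally in $L^2$. That function is locally in $H^2$, so $B$ has nontangential limits $B^*$ almost everywhere.

In the same way, $\tilde uB$ is the sum of a function locally in $H^1$ and of the Cauchy transform of $\bar\p(\tilde uB)$. The means of the modulus of this transform over discs of radius $y/2$ in a cone at $x$ are bounded by a multiple of $\iint|\bar\p(\tilde uB)(\z')|\,|x-\z'|^{-1}$. This is an integrable function of $x$. It follows that $\tilde u$ is nontangentially bounded at almost every point where $B^*\ne0$. By the theorems of Privalov \cite[Ch.~XIV]{Z}, a holomorphic function that is not identically zero has a finite, nonzero nontangential limit at almost every point at which it is nontangentially bounded. In view of Lemma 4, for almost every $p$ with $B^*(0)\neq0$, both $\log|u|$ and $\chi$ are bounded on the curve $\gamma_p(iy)$.

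We claim that $\liminf_{y\to0}|BU/y-1|=0$ along almost every such curve. Otherwise there is a set of curves of positive measure on which, for some $\e$ and all $y<\e$,
\[
|B|\ge\e,\qquad|u|\ge\e,\qquad|\chi|\le1/\e,\qquad|\be_1-1|\ge\e .
\]
There $(1+|\be_1|)^{-1}\lesssim s\lesssim1$, since $s\approx y/U$. By (3.1) and Chebyshev's inequality, the part of this region where $|\be_1|\le C$ has positive average $\langle\cdot\rangle_1$ if $C$ is large. On that part $s\approx1$ and $dV_2/r_2\gtrsim dV_1/r_1$, contradicting the last assertion of (3.1).

By the claim and (2.4), for almost every $p$ we have $0\le B^*(x)\lesssim y/\uU(x+iy)$ for almost every $x$. The holomorphic part of $B$ is then locally in $H^2$ and is uniformly $O(y^{-1/2})$, and its imaginary part has uniformly H\"older boundary values. Subtracting a Schwarz integral and reflecting shows that it is H\"older continuous, with uniform bounds. These conclusions pass to every $p$, because $B_1$ is continuous in the interior.
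\end{proof}

\section*{4. An A Priori Inequality}

\begin{proposition}
Let $M(\rho)=B_1(p)+\rho^2$. Then $|B|+|Q|\lesssim M(|\z|)$ on $D^+$. For each small $\rho$ there are real numbers $c_1,c_2$, with $|c_2|\le C$, such that
\[
B(\z)=B_1(p)+c_1\z+c_2\z^2+O\big(\rho^\sigma M(\rho)\big)\qquad\text{for }|\z|\le\rho. \tag{4.1}
\]
\end{proposition}

\begin{proof}
Add a small $\e>0$ to $M$, so that $A=1+\sup(|B|+|Q|)/M(|\z|)$ is finite. We bound $A$ independently of $\e$. Since $Q$ vanishes on the diameter, we may cut it off near the semicircle and represent it in terms of $\bar\p Q$ by the modified Cauchy kernel
\[
\frac1{\z-\z'}\Big(\frac{\z-\bar\z}{\z'-\bar\z}\Big)^4 .
\]
As $M(|\z'|)\lesssim M(|\z|)\,|\z'-\bar\z|^2/y^2$, (2.6) gives first the bound for $Q$ and then the bound for $\bar\p B$ in
\[
|Q|\lesssim A\,y^\sigma M(|\z|),\qquad |\bar\p B|\lesssim A\,y^{\sigma-1}M(|\z|). \tag{4.2}
\]

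Extend $B$ continuously to the full disc by $B(\bar\z)=\overline{B(\z)}$, and apply the Cauchy--Pompeiu formula for $|\z|\le\rho$. The region $|\z'|\le2\rho$ contributes $O(A\rho^\sigma M(\rho))$. In the remaining integrals expand the kernel to second order in $\z$; the remainder has the same bound. This gives (4.1), with an extra factor $A$ in the error. The coefficients are real by symmetry.

Fix a small $\rho_1$, and let $2\rho\le\rho_1$. Using (4.2) where $|\z'|\le\rho_1$, and $|\bar\p B|\lesssim|y|^{\sigma-1}$ elsewhere, we obtain
\[
|c_2|\le C(\rho_1)+CA\big(\rho_1^\sigma+\rho^{\sigma-2}M(0)\big).
\]
Since $B(\pm\rho)\ge0$, the term $|c_1|\rho$ is bounded by the sum of the others. Hence $|B|+|Q|\le(C(\rho_1)+C\rho_1^\sigma A)M(\rho)$ for $|\z|\le\rho$. For larger $\rho$ this is trivial. Choosing $\rho_1$ small gives $A\le C$.

Now let $\e\to0$. Then $|c_2|\lesssim1+\rho^{\sigma-2}B_1(p)$. If the second term is the larger, move $c_2\z^2$ into the error.
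\end{proof}

\begin{lemma}
The functions $\be_j$ and $I_j$ are bounded. Moreover
\[
B_j(p)\lesssim y/U_j(p+yN_j),\qquad \Re\be_j\ge-CI_j-Cr^\sigma . \tag{4.3}
\]
\end{lemma}

\begin{proof}
By (2.4) and Propositions 1 and 2, $|B(iy)|\lesssim y/\uU(iy)$. Thus $|\be_1|\lesssim1+U/\uU$. On the other hand $y|d\log U|\lesssim1+|\be_2|$ on $D^+$. Suppose that $2+|\be_2|\le K$ on the disc of radius $y/2$ about $iy$. Then $U\ge U(iy)/2$ on a disc of radius $cy/K$, and the supersolution property gives $U(iy)\lesssim\uU(iy)\log K$.

Hence $K(t)=2+\sup_{r_1\ge t}(|\be_1|+|\be_2|)$ satisfies $K(t)\le C\log K(t^2)$ for small $t$. If $K(t)$ were ever large, $K(t^{2^i})$ would grow like a tower of exponentials, whereas $K(t)\lesssim1/t$. So the $\be_j$ are bounded and $U\approx\uU$. The bounds for $I_j$ and $B_j(p)$ now follow from (2.4) and Proposition 1. Finally, (4.1) with $\rho=y$ gives $\Re B(iy)\ge-Cy^2$ for small $y$, and (2.5) converts this into the last inequality.
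\end{proof}

By Lemmas 3 and 6, the derivatives of $\log r_j$, $\chi_j$ and $\log I_j$ along $r_iT_i$ and $r_iN_i$ are bounded, with no loss of $r^{-\e}$. We use this below without comment.

\section*{5. Opposite Normals}

The bound $U\lesssim1/y$ still allows $U$ to behave like the Poisson kernel $\Im(-1/\z)$. This section excludes that behavior.

\begin{proposition}
$U_j(p+yN_j)\lesssim U_j(p+y'N_j)\lesssim1$ whenever $y\le y'\le r_0$.
\end{proposition}

By (2.3), $r_2N_2\log I_2=1+\Re\be_1$. Suppose that $I_2\gtrsim1$ at some point. Since $I_2$ is bounded, we can move inward along $N_2$, multiplying $r_2$ by a bounded factor, to a point at which
\[
\Re\be_1\le-\tfrac12 . \tag{5.1}
\]
By (4.3), $I_1\gtrsim1$ there, and hence also at the original point. By symmetry, $I_1\gtrsim1$ if and only if $I_2\gtrsim1$.

In particular, $\Re\be_2\le-\frac12$ implies $I_1\gtrsim1$. So there are $c_0,r_*>0$ such that $r_1N_1\log I_1\ge\frac12$ wherever $I_1\le c_0$ and $r_1\le r_*$. For $p\in\p\Om_1$ let $h(p)$ be the infimum of the $y\le r_*$ for which $I_1(p+yN_1)\ge c_0$, with $h(p)=r_*$ if there are none. On the normal at $p$ we then have
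\[
I_1\ge c_0\ \ (h<y<r_*),\qquad I_1\le c_0(y/h)^{1/2}\ \ (y<h),\qquad B_1(p)\lesssim h(p)^2, \tag{5.2}
\]
the last by (4.3). We shall prove that $h$ is bounded below.

\begin{lemma}
There are $c,\kappa_0>0$ with the following property. Let $0<\kappa\le\kappa_0$ and $\om>0$. Suppose that $\de=r_1(z_0)$ is sufficiently small in terms of $\kappa$ and $\om$, and that
\[
h(\pi_1z_0)\le\de^{1+\kappa},\qquad \om_1(z_0)\ge\om .
\]
Then there is a point $z_*$ of depth $\de_*\approx\de$, with $h(\pi_1z_*)\le\de_*^{1+\kappa/5}$, at which $\log\om_1+|w|^2$ exceeds its value at $z_0$ by at least $c\om^2$.
\end{lemma}

\begin{proof}
We construct a disc of definite size through $z_0$ on which $h$ remains small. Put $Y=\de^{-\kappa}$. The exponents $\sigma$ below do not depend on $\kappa$, and $\kappa_0$ is chosen so small that $Y^{10}\de^{\sigma}\le1$ for all of them.

\emph{Step 1: a family of discs.} Let $g(\tau)$ be the point with coordinates $w(z_0)+\tau r_2(z_0)T_2(z_0)$. Since $I_1(z_0)\ge c_0$, there is a fixed disc $D\Subset\{\Im\tau>-1\}$ containing $0$ and a point $\tau_1$ such that (5.1) holds at $g(\tau_1)$. We may shrink $D$ slightly several times. On $g(D)$ we have $r_1\approx\de$ and $I_1\approx1$.

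By (1.2) there is a bounded real function $a$ with $a(0)=0$ and $da=g^*\al_1+O(\de^{1/3})$. By (1.4), $e^{-a}\nu_1\circ g$ is within $O(\de^{1/3})$ of a holomorphic covector, whose norm is bounded above and below. So there is a bounded holomorphic $v:D\to\CC^n$ with $\nu_1(v)=e^a+O(\de^{1/3})$. In the coordinates $z$, set
\[
\Gamma(\tau,\la)=g(\tau)+\de\la v(\tau),\qquad \hat r(\tau)=e^{-a(\tau)}r_1(g(\tau))/\de .
\]
We consider only those $\la$ with $|\la|\le2Y$ and $\Im\la+\hat r\ge1/Y$. The vector $v-e^aT_1$ is bounded, and its normal component is $O(\de^{1/3})$. So if $\la_0$ is bounded and $p$ is the foot of $\Gamma(\tau,\la_0)$, then by (1.5),
\[
\Gamma(\tau,\la)\quad\text{is close to}\quad\gamma_p\big(\de e^a(\la-\Re\la_0+i\hat r)\big). \tag{5.3}
\]
In particular $I_1\approx1$ at $\Gamma(\tau,iy)$ for $0\le y\le Y$, by (5.2).

Let $a'(\tau,y)$ be the integral of $\al_2$ from $\Gamma(\tau,0)$ to $\Gamma(\tau,iy)$. The derivatives of $\Gamma$ at these points have bounded Kobayashi length, and $g^*\al_2=O(r_2)$. Hence $da'=\Gamma^*\al_2+O(Y\de^\sigma)$, by (1.2). Define
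\[
\hat b(\tau,y)=e^{a'-a}\,b_1(\Gamma(\tau,iy))\,r_2(z_0)/\de .
\]
From the definition of $\mu_1$,
\[
2i\,\p_\tau\hat r=\hat b(\tau,0)+O(\de^\sigma). \tag{5.4}
\]
By Lemma 3, $a'-\chi_1$ is independent of $y$ up to $O(Y\de^\sigma)$. By (2.5), therefore, $\hat b$ equals $\de^{-2}B_1$ times a factor $\approx1$ depending only on $\tau$, up to an error $O(1/Y)$.

Suppose that the foot $p$ in (5.3) satisfies $h(p)\lesssim\de$, as it does when $\la_0$ is small. Apply (4.1) with $\rho=CY\de$. Its error term is $O(\de^2/Y^2)$. Evaluating at the real point $h(p)+\de/Y$ and using $|B|\lesssim M$ shows that $|c_1|\lesssim h(p)+\de/Y$. Thus
\[
\hat b(\tau,y)=c_*\,(iy-\Re\la_0+i\hat r)^2+O\big((1+y)(h(p)/\de+1/Y)\big), \tag{5.5}
\]
where $c_*$ is real, bounded, and independent of $y$. Taking $y=Y$ gives $c_*=-Y^{-2}\hat b(\tau,Y)+O(1/Y)$.

\emph{Step 2: $c_*$ is nearly a positive constant.} Let $X=\p_\tau\Gamma(\tau,iY)$. As $\ell_1$ is Lipschitz, $\ell_1(X)\le\ell_1(g')+C\de Y\lessapprox\de^{1/2}$. Also $\ell_1(T_2)\lessapprox r_1^{1/2}/r_2$, and $r_1\approx Y\de$. Now
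\[
\nabla_{\bar X}b_1=(d\mu_1-\al_1\wedge\mu_1)(\bar X,T_2)+\mu_1\big(\bar XT_2+\al_2^{0,1}(X)T_2\big).
\]
So (1.2) and (2.1) give $|\nabla_{\bar X}b_1|\lessapprox Y^{-1/2}r_1/r_2$. Because $I_1\approx1$, this says that $|\p_{\bar\tau}\hat b(\tau,Y)|\lessapprox Y^{3/2}$.

The function $Y^{-2}\hat b(\cdot,Y)$ is thus nearly holomorphic and nearly real, so it is within $O(Y^{-1/3})$ of a real constant. At $g(\tau_1)$ we have $\Re B_1\le-c\de^2$ by (5.1). Since $B_1(p)\ge0$ and $c_1$ is real, (4.1) with $\la_0=0$ forces $c_2\gtrsim1$ there. From now on, then, $c_*$ denotes a constant $\approx1$, and (5.5) holds at $y=0$ with an additional error $O(\de^{\kappa/3})$.

\emph{Step 3: propagation.} Let $m(\tau)=i/(1-ic_*\tau)$, so that $m'=c_*m^2$ and $m(0)=i$. For $|\tau|\le\tau_0$, a small constant, let $p_\tau$ be the foot of $\Gamma(\tau,i-m(\tau))$. Put
\[
S(t)=\de^{\kappa/3}+\sup_{|\tau|\le t}\big(h(p_\tau)/\de+|\hat r-\Im m|\big).
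\]
Then $S(0)\le2\de^{\kappa/3}$ and $S(\tau_0)\le C$. We claim that
\[
S(t+\rho)\le C\big(S(t)+\rho S(t+2\rho)\big)\qquad(0<\rho\le t,\ \ t+2\rho\le\tau_0), \tag{5.6}
\]
and that the same holds for $t=0$ with $C_\e\de^{-\e}$ in place of $C$.

By (5.4) and (5.5), $|d(\hat r-\Im m)|\lesssim S(|\tau|)$. So if $y$ is a large multiple of $S(t)+\rho S(t+2\rho)$, then $|\hat r-\Im m|\le y/2$ for $|\tau|\le t+2\rho$. We may assume that $y\le1$. Consider the holomorphic disc $\tau\mapsto\Gamma(\tau,iy-m(\tau))$, for $|\tau|<t+2\rho$. By (5.3), its points are close to points of depth $\approx\de y$ on the normals at $p_\tau$. For $|\tau|\le t$ these depths exceed $h(p_\tau)$, so $I_1\gtrsim1$.

On each disc of radius $3\rho/2$ centered on $|\tau|=t$, the oscillation of $\chi_1$ is bounded, by Lemma 3. There $I_1^q$ is comparable to a constant multiple of the positive superharmonic function $\varrho_2^q$. Hence $I_1\gtrsim1$ for $|\tau|\le t+\rho$, and (5.2) gives $h(p_\tau)\lesssim\de y$. This proves (5.6). When $t=0$, use Lemma 2 instead to get $I_1\gtrapprox1$.

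To iterate, put $L=\log(1/\de)$, and let
\[
t_0=0,\qquad t_1=\de^\e,\qquad t_{j+1}=t_j+\min\big(t_j,\,1/(\e L)\big).
\]
With $S_j=S(t_j)$ and $\theta=C/(\e L)$, we have $S_1\le\de^{-\e}S_0+\theta S_2$ and $S_{j+1}\le CS_j+\theta S_{j+2}$. Since $\theta\to0$ as $\de\to0$, induction gives
\[
S_j\le(2C)^j\de^{-\e}S_0+2\theta S_{j+1}.
\]
There are $O(\e L)$ indices with $t_j\le\tau_0$, and at least $c\e L$ of them have $t_j\ge\tau_0/2$. Therefore $S(\tau_0/2)\lesssim\de^{-C\e}S_0+(2\theta)^{c\e L}$. The last term is $O(\de^\infty)$. Choosing $\e$ small in terms of $\kappa$, we conclude that $S(\tau_0/2)\le\de^{\kappa/4}$.

\emph{Step 4: the gain.} Each point $\Gamma(\tau,i-m(\tau))$ with $|\tau|\le\tau_0/2$ has depth $\de e^a(1+o(1))$, and satisfies the required bound for $h$. Let $w(\tau)$ and $\Theta(\tau)$ be the values of $w\circ\Gamma$ and $\p_\la(w\circ\Gamma)$ at $(\tau,i-m(\tau))$. Both are holomorphic in $\tau$. By (1.5), $|\Theta|=\om_1+o(1)$. Since $\p_\tau(w\circ\Gamma)(0,0)=O(r_2)$, we have $w'(0)=c_*\Theta(0)+o(1)$. So the mean of $\log|\Theta|+|w|^2$ over $|\tau|=\tau_0/2$ exceeds its value at $0$ by at least $\tau_0^2|w'(0)|^2/4\gtrsim\om^2$. Take for $z_*$ a suitable point of this circle.
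\end{proof}

\begin{proof}[Proof of Proposition 3]
Suppose that $h(p)\le t^2$, with $t$ very small. Since $e^{\chi_1}=r_1r_2/I_1$, we have $\chi_1(p+tN_1)\le\log t+C$. By (2.3), $\int_t^{r_0}\om_1\,dy/y\gtrsim\log(1/t)$. As $\om_1$ is bounded, there is a constant $c>0$ such that
\[
\om_1(p+yN_1)\ge c\quad\text{for some }y\in[t,t^c]. \tag{5.7}
\]
Starting from this point, Lemma 7 can be applied any prescribed number of times if $t$ is small enough. Because $w$ is bounded, $\om_1$ stays bounded below throughout. So each application increases $\log\om_1+|w|^2$ by a fixed amount. But this function is bounded above, a contradiction.

Thus $h\gtrsim1$, and $I_1\lesssim r_1^{1/2}$ by (5.2). The same holds for $I_2$, so $\Re\be_j\ge-Cr^\sigma$ by (4.3). Now integrate (2.3).
\end{proof}

\section*{6. The Commutator of the Two Normals}

Let $\mathcal W=[N_1,N_2]+\al_2(N_1)N_2-\al_1(N_2)N_1$.

\begin{lemma}
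If $\varphi$ is holomorphic and $|\varphi|\le1$ on the part of $\Om_1$ within distance $\rho$ of $z_0$, then $r_1r_2|\mathcal W\varphi|\le C_\rho r^\sigma$ at $z_0$.
\end{lemma}

\begin{proof}
Apply (4.1) at the scale $y^{1/2}$, where $|c_1|y^{1/2}\lesssim B_1(p)+y$. For $|\z|\le2y$ we obtain
\[
|B(\z)-B_1(p)|\lesssim y^\sigma(B_1(p)+y)\lesssim y^{1+\sigma}/U(iy),
\]
by (4.3) and Proposition 3. By (2.5), $e^{\chi_1}b_1$ is constant to the same accuracy for $|\z-iy|\le y/2$. Interpolation and Lemma 3 then show that $E_1b_1$ is negligible. Let $W=E_1E_2-E_2E_1$. Since $2iE_1r_1-1$ is negligible, so is $Wr_1$. By symmetry, so is $Wr_2$.

On functions of weight zero, $r_1r_2W$ acts as a vector field $Z$ of type $(1,0)$. Let $\Phi$ be a bounded holomorphic function, possibly vector valued, and let $P=Z\Phi$. By (2.2), $r_1r_2\mathcal W\Phi+P$ is negligible, so it suffices to estimate $P$. By (2.2) and the preceding paragraph, $\bar ZP$, $Z\bar ZP$ and $\bar ZZP$ are negligible. So is $Z\log r_1-\al_1(Z)$. With $\mathcal D=\Re\bar ZZ$, it follows that
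\[
\mathcal D\log|P|^2\ge-Cr^\sigma|P|^{-2},\qquad \mathcal D|\Phi|^2\ge|P|^2-Cr^\sigma,
\]
\[
|Z\log r_1|^2+|\mathcal D\log r_1|\lesssim|Zz|^2+r^\sigma .
\]

First take $\Phi=z$. For large $A$ and small $\e,t>0$, consider
\[
\Theta=\log|P|^2+A|\Phi|^2+\e\log r_1-2\e\log(r_1+t).
\]
This tends to $-\infty$ at $\p\Om_1$, since $|P|\lessapprox1$. At an interior maximum $\mathcal D\Theta\le0$, which forces $|P|^4\lesssim r^\sigma$ there. So if $\e$ is small, $\Theta$ is bounded above independently of $t$. Letting $t\to0$ shows that $Zz$ is negligible.

Now take $\Phi=\varphi$. The calculus of \S2 applies to $\varphi$ on the ball of radius $\rho/2$ about $z_0$, with constants depending on $\rho$, since discs may be shrunk by a fixed factor. Add $\log\kappa^2$ to $\Theta$, where $\kappa$ is a cutoff function for that ball. As $Z\kappa$ and $\mathcal D\kappa$ are negligible, at a maximum we have $|P|^2\lesssim r^\sigma(|P|^{-2}+\kappa^{-2})$. Hence $\kappa|P|\lesssim r^{\sigma/4}$ there, and we conclude as before.
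\end{proof}

\begin{lemma}
We have $\om_2\lesssim U_1^\sigma$. Moreover, let $z_s=p+sN_1$, and let $V_s=e^{\chi_1}N_2(z_s)$, written in the coordinates $z$. For $y\le s\le r_0$, the vector
\[
X_s=V_y+(s-y)\big(dN_1(V_y)+\al_1(V_y)N_1\big),
\]
placed at $z_s$, satisfies $|X_s|_2\lesssim s^\sigma/U_1(z_y)$.
\end{lemma}

\begin{proof}
By the definitions of $\mathcal W$ and $\chi_1$,
\[
\p_sV_s=dN_1(V_s)+\al_1(V_s)N_1+e^{\chi_1}\mathcal W .
\]
Since $dN_1$ and $\al_1$ are pulled back from the boundary, $X_s$ is the solution of the homogeneous equation with $X_y=V_y$. By Duhamel's formula, $V_s-X_s$ is the integral over $y<t<s$ of vectors $R_t+O(s|R_t|_1)$, where $R_t=e^{\chi_1}\mathcal W(z_t)$. Apply Lemma 8 at $z_t$ to the components of $z$ and of $F(z+(s-t)N_1(p))$. The latter is defined on the part of $\Om_1$ in a ball of fixed radius. This gives
\[
|V_s-X_s|_1+|V_s-X_s|_2\lesssim\int_y^s\frac{t^{\sigma-1}}{U_1(z_t)}\,dt .
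\]
By (2.4) and Proposition 3, $U_1(z_t)\gtrsim\max(t,U_1(z_y))$. Since $|V_s|_2=r_2(z_s)/U_1(z_s)$, the second assertion follows. Taking $s=r_0$ gives $|V_y|_1\approx|X_{r_0}|_1\lesssim U_1(z_y)^{\sigma-1}$. This is the first assertion, because $\om_2=U_1|V_y|_1$ at $z_y$.
\end{proof}

The next lemma says that the winding cannot keep decreasing as one moves inward.

\begin{lemma}
Let $z(t)$, for $t_0\le t\le t_1$, be the points of a normal of $\Om_2$, with $r_2(z(t))=t$ and $t_1$ sufficiently small. If $U_1(z(t_0))\ge c$ and $\chi_2(z(t))\le\chi_2(z(t_0))$ for all $t$, then $t_1/t_0\le C(c)$.
\end{lemma}

\begin{proof}
Fix a small $s_0$. We may assume that $r_1(z(t))\le s_0$. In the coordinates $z$, consider the surface
\[
\Sigma(t,s)=z(t)+s\,e^{\chi_2(z(t))-\chi_2(z(t_0))}N_1(z(t)),\qquad0\le s\le s_0 .
\]
On it $r_1\le2s_0$. The vector $\p_t\Sigma$ is $e^{-\chi_1(z(t))}$ times the vector of Lemma 9 issuing from $z(t)$. Hence $|\p_t\Sigma|_2\lesssim s_0^\sigma/t$. Also $\|\p_t\Sigma\|_2\lessapprox1/t$, by (1.5) and Lemma 2. Put
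\[
A(t)=\chi_1(\Sigma(t,s_0))-\chi_1(z(t))=\int_0^{s_0}\al_2(\p_s\Sigma)\,ds .
\]
By Stokes' formula and (1.2), $|A'(t)|\le Cs_0^\sigma/t\le1/(2t)$. Now
\[
r_2(\Sigma(t,s_0))=t\,e^{A(t)}\,U_1(\Sigma(t,s_0))/U_1(z(t)).
\]
At $t=t_0$ the left side is $\gtrsim1$, since $r_1\ge s_0$ there. So $t_0e^{A(t_0)}\gtrsim c$. At $t=t_1$, Proposition 3 gives $t_1e^{A(t_1)}\lesssim1$. Thus $(t_1/t_0)^{1/2}\lesssim1/c$.
\end{proof}

\section*{7. H\"older Continuity}

A zero of $B_1$ forces the winding to grow at a rate almost twice that of $\log r_1$. We shall see that this cannot happen in both domains.

\begin{lemma}
If $B_1(p)\le y^2$, then $\chi_1(p+yN_1)\le\frac95\log y+C$.
\end{lemma}

\begin{proof}
Let $\tilde Q=H^{-4/9}Q$. By Proposition 3, $r_2^{1/2}|H|^{-4/9}\approx r_2^{1/18}U^{4/9}\lesssim y^\sigma$ on $D^+$. So Lemma 5 and Proposition 2 give
\[
|\tilde Q|\lesssim y^\sigma,\qquad|\bar\p\tilde Q|\lesssim y^{\sigma-1}\big(|\tilde Q|+M(|\z|)\big).
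\]
The argument for the first inequality in (4.2), followed by absorption, yields $|\tilde Q|\lesssim M(|\z|)$. At the point $iy$ of the statement, $M\le2y^2$. Since $\xi(f')=\eta_p(\gamma_p')=1+O(y)$ and $|\nu_2(f')|\lesssim r_2/y$,
\[
1\lesssim|\xi(T_2)|\,|\nu_2(f')|+|\xi\wedge\nu_2|\,|f'|\lesssim yU+y\,e^{-5\chi/9}.
\]
The term $yU$ is small for small $y$, and the lemma follows.
\end{proof}

\begin{proposition}
$F$ and $G$ are H\"older continuous, and $r_1\approx r_2$. On each half-disc, $\xi$ is continuous up to the diameter, uniformly in $p$. On the diameter it equals $\nu_2(f)$ times a positive function bounded above and below.
\end{proposition}

\begin{proof}
We claim that $B_1$ is bounded below on $\p\Om_1$. Suppose that $B_1(p)\le t^2$, with $t$ very small. By Lemma 11, and as in (5.7), there is a point $z_0=p+yN_1$ with $t\le y\le t^c$ and $\om_1(z_0)\gtrsim1$. By Lemma 9 and Proposition 3, $U_2(z_0)\approx1$; that is, $\chi_2(z_0)=\log y+O(1)$. Put $t_0=r_2(z_0)$. Then $t_0=U_1e^{\chi_1}\lesssim y^{9/5}$ by Lemma 11, so
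\[
\chi_2(z_0)\ge\tfrac59\log t_0-C .
\]
Let $z(s)$ be the normal of $\Om_2$ through $z_0$, parametrized by depth. By (4.3), $B_2\lesssim t_0$ at its foot. So Lemma 11, with the indices exchanged, applies at $t_1=Ct_0^{1/2}$ and gives
\[
\chi_2(z(t_1))\le\tfrac9{10}\log t_0+C .
\]

Thus $\psi(s)=\chi_2(z(s))+\frac12\log s$ satisfies $\psi(t_0)\ge\frac{19}{18}\log t_0-C$ and $\psi(t_1)\le\frac{23}{20}\log t_0+C$. Hence $\psi(t_0)-\psi(t_1)\to\infty$ as $t\to0$. Let $\psi$ attain its maximum over $[t_0,t_1]$ at $t_*$. Since $\psi$ is a Lipschitz function of $\log s$, we have $t_1/t_*\to\infty$. At $z(t_*)$ we have $r_2N_2\chi_2\le-\frac12$. So $\om_2\gtrsim1$ there, and $U_1\gtrsim1$ by Lemma 9. Finally, $\chi_2(z(s))\le\chi_2(z(t_*))$ for $t_*\le s\le t_1$. This contradicts Lemma 10, and the claim is proved.

By symmetry $B_2\gtrsim1$ also. By (2.4) and (4.3), $U_j\approx r_j$. Lemma 9 now gives $\om_j\lesssim r^\sigma$. Hence $\chi_j$ is continuous on $\overline\Om_j$, and $r_1\approx r_2$. The normal derivative of $F$ is $O(r^{\sigma-1})$, and its complex tangential derivatives are $O(r^{-1/2})$ by (1.5). So $F$ is H\"older continuous, and likewise $G$. Finally $\xi=e^{-\chi}B\,\nu_2+O(y^\sigma)$.
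\end{proof}

\section*{8. Higher Derivatives}

In this section $r$ denotes either depth, and $\nabla^j$ denotes the ordinary derivatives of order $j$ in the natural coordinates. Write $\phi\in\Lambda^a$ if $|\nabla^j\phi|\lesssim1+r^{a-j}$ for all $j$. If $k\ge a+1$, a product of two or more derivatives of such functions, of positive orders with sum $k$, is
\[
O\big(r^{a+\min(a,1)-k}\big). \tag{8.1}
\]
Assume that $F,G\in\Lambda^{s_0}$. We show that $F,G\in\Lambda^s$, for nonintegral $s_0,s$, in each of the following cases:
\[
\text{(a) }0<s_0<s<\min(1,2s_0);\qquad\text{(b) }s_0=0.9,\ s=1.1;\qquad\text{(c) }1.1\le s_0<s<s_0+0.1 .
\]
Together with Proposition 4, this proves the Theorem.

Let $P_1=(F')^{-1}$ on $\Om_1$ and $P_2=(G')^{-1}$ on $\Om_2$. Then $P_j\in\Lambda^{s_0-1}$, and $\nu_jP_j$ is bounded by Proposition 4. Fix an integer $k>s+2$. For $0<\de<1$ put
\[
m(t)=t^{s_0}(t+\de)^{s-s_0}.
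\]
Then $m(t)\ge t^s$, the function $m(t)/t^{s_0}$ increases, and $m(t)/t^s$ decreases.

\begin{lemma}
Suppose that $|\nabla^kP_j|\le K\,m(r)r^{-k-1}$ for $j=1,2$, within distance $\rho$ of $p\in\p\Om_1$ and of $F(p)$, respectively. Then
\[
|\nu_j\nabla^kP_j|\le(CK+C_\rho)\,m(r)r^{-k}
\]
within some distance $\rho'$ of these points. Here $\rho'$ and $C_\rho$ depend on $\rho$, while $C$ does not. None of them depends on $\de$, $K$ or $p$.
\end{lemma}

\begin{proof}
Write $K'$ for any quantity $CK+C_\rho$, and shrink the neighborhoods as needed. Integration along normals gives
\[
|\nabla^iP_j|\le K'm(r)r^{-i-1}\qquad(s-1<i\le k). \tag{8.2}
\]
We claim that
\[
|\nabla^kF|\le K'm(r)r^{-k}. \tag{8.3}
\]
In case (a), use $F'=P_2\circ F$, (8.2) with $i=0$, and Cauchy's estimates. In case (b), differentiate $F'=P_2\circ F$ along a unit vector $e$. The normal part of $F'e$ is bounded, so by (8.2) it contributes at most $K'm(r)r^{-2}$. The complex tangential part is $O(r^{-0.1})$, and complex tangential derivatives of $P_2$ are $O(r^{-0.6})$. So that part contributes $O(r^{-0.7})$, which is $O(m(r)r^{-2})$. Cauchy's estimates again give (8.3). In case (c), differentiate $F'=P_1^{-1}$ and use (8.2), together with (8.1) for $a=s_0-1$.

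Consider a half-disc centered near $p$. By (8.1) and (8.3), every smooth function $\phi$ of $f$ satisfies
\[
|\nabla^k\phi|\le K'm(y)y^{-k}. \tag{8.4}
\]
If $\phi\in\Lambda^{s_0}$ satisfies (8.4), then on a smaller half-disc so does any bounded harmonic function that agrees with $\phi$ on the diameter. This is the Hardy--Littlewood--Zygmund description of Lipschitz classes \cite[Ch.~V]{S}. Its proof for $m(t)=t^s$ uses only the inequality
\[
\int_0^tm(x)\,\frac{dx}x+t^k\int_t^1m(x)\,\frac{dx}{x^{k+1}}\lesssim m(t),
\]
which holds here uniformly in $\de$.

Let $e=T_2(f(0))$. By Proposition 4, $\log\xi(e)$ is defined near $0$. It is holomorphic up to a smooth function, and on the diameter its imaginary part equals $\arg\nu_2(f)(e)$. So it satisfies (8.4). The same argument with $m(t)=t^{s_0}$ shows that it belongs to $\Lambda^{s_0}$. On the diameter $\xi=\xi(e)\,\nu_2(f)/\nu_2(f)(e)$, which is a smooth function of $f$ and $\log\xi(e)$. Hence $\xi$ satisfies (8.4) too.

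Now $\xi=\eta_p\,P_1(\gamma_p)$. By Leibniz's rule and (8.2),
\[
|\nu\,\p_T^kP_1|\le K'm(r)r^{-k},
\]
where $\nu$ and $T$ are frozen at their values on a given normal. This holds throughout the balls of radius $r/2$ centered on that normal, since freezing costs only $O(r|\nabla^kP_1|)$. The function $\nu\,\p_T^kP_1$ is holomorphic, so $|\nu\,\p_T^k\nabla^kP_1|\le K'm(r)r^{-2k}$ on the normal. Integrating $k$ times along it proves the lemma for $j=1$. The case $j=2$ is symmetric.
\end{proof}

\begin{proof}[Conclusion of the proof of the Theorem]
Let $\Psi=A(|z|^2+|w|^2)$, with $A$ large, and put
\[
\mathcal M=\sup\ e^{\Psi}\,\frac{r^{k+1}}{m(r)}\,\max_j|\nabla^kP_j| ,
\]
the supremum being taken over the whole domain. It is finite because $\de>0$. We bound it independently of $\de$.

Since $F$ and $G$ are uniformly continuous, there is $\rho=\rho(A)$ such that $\Psi$ varies by at most $1$ on the neighborhoods in Lemma 12. Suppose that $\mathcal M$ is very large in terms of $A$. Then that lemma gives
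\[
|\nu_j\nabla^kP_j|\le C\mathcal M e^{-\Psi}m(r)r^{-k}
\]
near the boundary, with $C$ independent of $A$. Moreover, the supremum is nearly attained at a point $x_0=(z_0,w_0)$ whose depth $t$ is as small as we please. By symmetry we may suppose that it is nearly attained by a column $V$ of a $k$-th derivative of $P_1$. With $x=(z,w)$, define a holomorphic vector field on $\Om_1$ by
\[
Z=\frac{t^{k+1}e^{\Psi(x_0)}}{\mathcal M\,m(t)}\;e^{2A\langle x-x_0,\,x_0\rangle}\,V .
\]
Then $|Z(z_0)|\ge c$. Wherever $t/2\le r_1\le2t$, we have
\[
|Z|\le Ce^{-A|z-z_0|^2},\qquad|\nu_1(Z)|\le Ct .
\]
These constants are independent of $A$.

By the second inequality, the solution of $g'=Z(g)$ with $g(0)=z_0$ exists on a complex disc $|\tau|\le c$, and its depth remains between $t/2$ and $2t$. By the first, $|g-z_0|\lesssim A^{-1/4}$ on that disc. Cauchy's estimate gives $|Z(z_0)|\lesssim A^{-1/4}$, a contradiction if $A$ is large.

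So $\mathcal M$ is bounded independently of $\de$. Letting $\de\to0$ in (8.3) gives $F\in\Lambda^s$, and likewise $G\in\Lambda^s$. Thus $F$ and $G$ are $C^\infty$ on the closures, where they are inverse to one another.
\end{proof}

\medskip
\noindent\textsc{Comments.}
No regularity theory for the $\bar\p$--Neumann problem has been used, and strictly pseudoconvex points play no special role. The existence of bounded holomorphic coordinates is essential in Lemmas 7 and 8 and in \S8, as the examples of \cite{B1} suggest it must be. The inverse mapping is used throughout, so the argument does not apply as it stands to proper mappings with branching.

\end{document}
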